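\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{construction}[thm]{Construction}
\newtheorem{defn}[thm]{Definition}

\newcommand{\So}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\Tel}{\mathrm{Tel}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Spec}{\operatorname{Spec}}

\title{Norms and Nilpotence in Motivic Ring Spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}
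\begin{document}
\begin{abstract}
We prove a nilpotence theorem for motivic ring spectra with
multiplicative transfers. If $E$ is a normed spectrum over a scheme
without formally real residue fields and $a \ge 2b$, then algebraic
cobordism detects nilpotence in $\pi_{a,b}E$. None of these
hypotheses can be dropped. Over an arbitrary scheme we deduce that a
normed spectrum with trivial algebraic cobordism is zero. This
supplies the step missing from the work of Bachmann and Hahn on the
motivic form of May's nilpotence conjecture.
\end{abstract}
\maketitle

\section{Introduction}
Devinatz, Hopkins and Smith proved that complex cobordism detects
nilpotence in the homotopy of every ring spectrum \cite{DHS}. The same
statement for motivic ring spectra and the algebraic cobordism
spectrum $\MGL$ is false. The Hopf map $\eta \in \pi_{1,1}\So$
vanishes in $\MGL$, and Morel showed that it is not nilpotent
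\cite{Morel}. Further failures of nilpotence are studied in
\cite{Hornbostel} and \cite{Gheorghe}.

Brun used smash induction to construct multiplicative transfers on
the homotopy of commutative equivariant ring spectra, and he applied
them to equivariant cobordism \cite{Brun}. Bachmann and Hoyois
constructed smash induction of motivic spectra along finite \'etale
maps. They call a motivic ring spectrum with the corresponding
transfers a {\em normed spectrum} \cite{BH}. Examples are the sphere
$\So$, motivic cohomology $H\Z$, algebraic $K$-theory and $\MGL$.

We show that these transfers restore the nilpotence theorem in half
of all bidegrees.
\begin{thm}\label{main}
Let $B$ be a quasi-compact quasi-separated scheme with no formally
real residue field, and let $E$ be a normed spectrum over $B$. If
$a \ge 2b$, then an element of $\pi_{a,b}E$ is nilpotent if and only
if its image in $\pi_{a,b}(\MGL \wedge E)$ is nilpotent.
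\end{thm}
All three hypotheses are needed. The powers of $\eta$ are
counterexamples for every negative value of $a-2b$. If $B$ has a
formally real residue field, then $1-\langle -1\rangle \in
\pi_{0,0}\So$ is a multiple of $\eta$ with signature $2$. Finally,
$\So[\eta^{-1}]$ is a non-zero $E_\infty$ ring spectrum whose unit
vanishes in $\MGL$.

For the unit of a normed spectrum no condition on the base is
required.
\begin{thm}\label{vanishing}
Let $E$ be a normed spectrum over any scheme. If
$\MGL \wedge E = 0$, then $E=0$.
\end{thm}
In particular no element of $\pi_{*,*}\So$ which vanishes in $\MGL$
can be invertible in a non-zero normed spectrum. For $\eta$ this was
observed in \cite[Section 12]{BH}.

May's nilpotence conjecture, proved by Mathew, Naumann and Noel
\cite{MNN}, implies that an $E_\infty$ ring spectrum with trivial
integral homology is zero. The motivic analogue was taken up by
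Bachmann and Hahn \cite{BHahn}, in what is to our knowledge the
closest earlier work. For a normed spectrum $E$ over a field of
exponential characteristic $p$ they prove that
$H\Z[1/p] \wedge E = 0$ implies $\MGL[1/p] \wedge E = 0$. In the
absence of a nilpotence theorem this leaves open whether $E[1/p]$
itself vanishes. Combining their theorem with ours we get:
\begin{thm}\label{may}
Let $E$ be a normed spectrum over a field of exponential
characteristic $p$. If $H\Z[1/p] \wedge E = 0$, then $E[1/p]=0$.
\end{thm}

The number $a-2b$ is called the {\em Chow degree} of $S^{a,b}$. An
element of Chow degree $c$ which vanishes in $\MGL$ factors through a
finite spectrum with cells in Chow degree $c+1$. Its $N$th power
therefore factors through the smash induction of this spectrum along
the universal polynomial of degree $N$ with distinct roots. For even
$c \ge 0$ and suitable $N$ we show that the map from the smash power
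to the smash induction lowers Chow degree. The reason is that on the
top cells this map is the antisymmetrizer. Lowering the Chow degree
disposes of the part of the problem which is invisible in the \'etale
topology, and the remaining part is covered by \cite{DHS}. At the
characteristic we use Artin--Schreier covers instead.

Proving nilpotence by extended powers goes back to Nishida
\cite{Nishida}. We take the use of the Chow degree from \cite{BKWX},
and the comparison with the \'etale topology from \cite{BEO}.

Here is a plan of the paper. Section \ref{normed} recalls normed
spectra and describes the universal maps which vanish in $\MGL$.
Section \ref{powers} introduces extended powers. Section
\ref{induction} contains the main step, the lowering of Chow degree.
Section \ref{charp} treats the characteristic. In Section
\ref{cobordism} we prove the three theorems above. Section
\ref{cells} is an appendix on smash nilpotence of maps between cell
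spectra.

\section{Normed Spectra}\label{normed}
We write $\SH(B)$ for the category of motivic spectra over $B$, we put
$T = S^{2,1}$, and we indicate base change by a subscript. We freely
use the six operations, purity, localization and continuity
\cite{CD}. A map is {\em smash nilpotent} if one of its smash powers is
zero.

A {\em finite cell spectrum} is a finite iterated extension of spheres
$S^{a,b}$, called its cells. We write $\C_n$ (respectively
$\C_{\le n}$) for the class of those which can be built from cells of
Chow degree $n$ (respectively at most $n$).

For a finite \'etale map $q \colon V \to U$, smash induction is a
functor $q_\otimes \colon \SH(V) \to \SH(U)$. We need the following
properties from \cite[Sections 3--5]{BH}. The functor $q_\otimes$ is
symmetric monoidal, and it commutes with sifted colimits and with base
change. For a split cover it is the smash product. It takes a finite
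pointed set to its smash power twisted by the cover. For $X$ smooth
and quasi-projective over $V$ it takes a Thom spectrum $\Th_X(\xi)$ to
the Thom spectrum of the induced virtual bundle on the Weil
restriction of $X$.

A normed spectrum over $B$ is a commutative ring spectrum $E$ with
coherent {\em norm maps} $q_\otimes E_V \to E_U$ for finite \'etale
maps $q$ of smooth $B$-schemes \cite[Section 7]{BH}. We only use that
the norm maps preserve units, that they are compatible with base change
between smooth $B$-schemes, and that for a split cover they are given
by multiplication.

\begin{lem}\label{points}
Let $E$ be a commutative ring spectrum over a quasi-compact
quasi-separated scheme $B$. If $x \in \pi_{a,b}E$ is nilpotent over
every residue field of $B$, then $x$ is nilpotent.
\end{lem}
\begin{proof}
The spectrum of the residue field at a point is the limit of the
affine, finitely presented, locally closed subschemes containing that
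point. By continuity $x$ is nilpotent on one of them. Since the
constructible topology is compact, finitely many such subschemes cover
$B$. Refining them to a stratification, we see by localization that
$E[x^{-1}]=0$. As the sphere is compact, $x$ is nilpotent.
\end{proof}

\begin{defn}
A spectrum over a field is {\em paved with $r$ cells} if it has the
form $\Th_X(\xi)$, where $\xi$ is a virtual bundle and $X$ is a smooth
quasi-projective variety partitioned into $r$ affine spaces. We require
the boundary of each of these to be a union of parts of smaller
dimension.
\end{defn}
By purity a paved spectrum $Z$ lies in $\C_0$. Note that
$T^b \wedge Z$ is paved for every $b \in \Z$.

\begin{lem}\label{universal}
Let $B$ be quasi-compact and quasi-separated, let $M \in \SH(B)$, and
suppose that $x \in \pi_{a,b}M$ vanishes in $\MGL \wedge M$. Then there
is a map $\iota \colon \So \to \Sigma Z$ over $\Spec \Z$, with $Z$
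paved over every field, such that $x$ factors through
$S^{a,b} \wedge \iota_B$.
\end{lem}
\begin{proof}
The spectrum $\MGL$ is the colimit of the Thom spectra
$Y = \Th_{\Gr}(\gamma - n)$ over the Grassmannians
$\Gr = \Gr_n(\A^{2n})$. Its unit is the inclusion $\So \to Y$ of the
fiber over the zero-dimensional Schubert cell $*$. By compactness $x$
vanishes in $Y \wedge M$ for some $n$. Equivalently, the composite
$$S^{a,b} \wedge Y^\vee \to S^{a,b} \xrightarrow{x} M$$
is zero. By duality $Y^\vee = \Th_\Gr(\xi)$, where $\xi$ is $n-\gamma$
minus the tangent bundle. By localization the fiber of
$Y^\vee \to \So$ is $Z = \Th_{\Gr \setminus *}(\xi)$, which is paved by
the remaining Schubert cells. Thus $x$ extends over
$S^{a,b} \wedge \Sigma Z$.
\end{proof}

\section{Extended Powers}\label{powers}
Let $\Conf_N(\A^m)$ be the scheme of $N$-tuples of distinct points of
$\A^m$. The symmetric group $\Sigma_N$ acts freely on it, and the
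quotient is smooth over $\Z$.

\begin{construction}
Let $k$ be a field, let $G$ be a subgroup of $\Sigma_N$, and let $P$ be
a smooth $G$-invariant subvariety of $\Conf_N(\A^m)_k$. Put $U = P/G$,
with structure map $h \colon U \to \Spec k$, and let
$q \colon V = P \times_G \{1,\dots,N\} \to U$ be the associated cover.
The {\em extended power} of $F \in \SH(k)$ is
$$D_P(F) = h_\sharp\, q_\otimes F_V,$$
where $h_\sharp$ is left adjoint to $h^*$. The cover splits over $P$,
so there is a natural map
$$\mu \colon F^{\wedge N} \wedge P_+ \to D_P(F).$$
A {\em stable point} of $P$ is a section $\sigma \colon \So \to P_+$ of
the projection $P_+ \to \So$ in $\SH(k)$.
\end{construction}

\begin{lem}\label{factor}
Let $E$ be a normed spectrum over $B$, let $\Spec \kappa \to B$ be a
field-valued point, and let $k$ be a subfield of $\kappa$. Suppose
that $x \in \pi_{a,b}E_\kappa$ factors through the base change of a map
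$\iota \colon S^{a,b} \to F$ in $\SH(k)$. Then for every stable point
$\sigma$ of $P$ the element $x^N$ factors through the base change of
$$\mu \circ (\iota^{\wedge N} \wedge \sigma) \colon
S^{aN,bN} \to D_P(F).$$
\end{lem}
\begin{proof}
Write $x = f \circ \iota_\kappa$. The cover $q_\kappa$ is pulled back
from the smooth $B$-scheme $\Conf_N(\A^m)_B/\Sigma_N$. Pulling back the
norm map of $E$ and composing with $q_\otimes f$, we get by adjunction a
map $D_P(F)_\kappa \to E_\kappa$. Over $\Conf_N(\A^m)_B$ the norm map
is multiplication. Hence the composite of this map with $\mu$ is the
projection to $F^{\wedge N}_\kappa$ followed by the $N$-fold product of
$f$.
\end{proof}

Now let $Z = \Th_X(\xi)$ be paved. For $H \le G$ the external sum of
$N$ copies of $\xi$ descends to $(X^N \times P)/H$, and we denote its
Thom spectrum by $Z_H$. The assignment $G/H \mapsto Z_H$ is a functor on
the orbit category of $G$, and $Z_e = Z^{\wedge N} \wedge P_+$. We
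extend it by sums to finite pointed $G$-sets.

\begin{lem}\label{skeleta}
Let $K$ be a finite pointed simplicial set. Then $D_P(K \wedge Z)$ is
the realization of the simplicial spectrum obtained by applying the
above functor to $K^{\wedge N}$. In particular it has a finite
filtration with $j$th quotient
$$\bigvee_s \Sigma^j Z_{G_s},$$
where $s$ runs over representatives for the orbits of non-degenerate
$j$-simplices of $K^{\wedge N}$ other than the base point. The map $\mu$
respects the skeleton filtrations. On the summand of a simplex $gs$ it
is $g^{-1} \colon Z_e \to Z_e$ followed by the projection
$Z_e \to Z_{G_s}$.
\end{lem}
\begin{proof}
For a finite set $A$ the Weil restriction of $(A \times X)_V$ along $q$
is $(A^N \times X^N \times P)/G$. This gives the statement in each
simplicial degree, and both $q_\otimes$ and $h_\sharp$ commute with
realization.
\end{proof}

\begin{lem}\label{strata}
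The spectrum $Z_H$ has a finite filtration, natural in $G/H$ and in $P$,
whose quotients are sums of Thom spectra. There is one summand for each
$H$-orbit of $N$-tuples $\alpha$ of cells of $X$, and it is a Thom
spectrum over $P/H_\alpha$, where $H_\alpha$ is the stabilizer of
$\alpha$.
\end{lem}
\begin{proof}
Filter $X^N$ by the dimension of the product cells. The strata of
$(X^N \times P)/H$ are then vector bundles over the varieties
$P/H_\alpha$. Now apply purity and homotopy invariance.
\end{proof}

\section{Induction of Cell Spectra}\label{induction}
We call a field {\em small} if it is either $\F_p$ or a finitely
generated field of characteristic zero which is not formally real.
Small fields are perfect and have finite cohomological dimension.

In this section $k$ is a small field of exponential characteristic $p$.
We take $P = \Conf_N(\A^1)$ and $G = \Sigma_N$. Extended powers are
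formed in $\SH(k)$, but all assertions are made in $\SH(k)[1/p]$.

\begin{thm}\label{lowering}
Let $Z$ be paved, let $d \ge 1$ be odd, and put $F = \Sigma^d Z$. There
exists $N \ge 1$ such that
$\mu \colon F^{\wedge N} \wedge P_+ \to D_P(F)$ factors through a
spectrum in $\C_{\le dN-1}$.
\end{thm}

\begin{cor}\label{awayfromp}
With $F$ and $N$ as above, let $\iota \colon S^{a,b} \to F$ be a map with
$a-2b = d-1$. Then $P$ has a stable point $\sigma$, and
$\mu \circ (\iota^{\wedge N} \wedge \sigma)$ is smash nilpotent.
\end{cor}
\begin{proof}
The cofiber $\A^N/P$ of $P_+ \to \So$ is built from Thom spectra of
bundles of positive rank over smooth varieties. By Morel's connectivity
theorem \cite{Morel} its group $\pi_{0,0}$ is zero, even before
inverting $p$. Thus $\sigma$ exists. After smashing with $S^{-aN,-bN}$,
the map in question factors through a composite $\So \to W \to M$ with
$W \in \C_N$ and $M \in \C_{\le N-1}$. Such a composite is smash
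nilpotent by Theorem \ref{smashnil}.
\end{proof}

\begin{example}
Suppose that $p \ne 2$ and that $-1$ is a square in $k$. Take $F = S^1$
and $N=2$. Up to homotopy $P \to U$ is the squaring map of
$\mathbb G_m$, so $D_P(S^1) = S^{2,1}/2$. This spectrum has cells of Chow
degree $0$ and $1$, whereas $F^{\wedge 2}$ has Chow degree $2$. The
resulting constraint on squares is modelled on Voevodsky's relation
$u^2 = \tau v$ in the motivic cohomology of $B\mu_2$ \cite{Voe1}.
\end{example}

The proof of Theorem \ref{lowering} needs two lemmas. A {\em Young
subgroup} of $\Sigma_N$ is the stabilizer of an $N$-tuple of elements of
some set.

\begin{lem}\label{young}
Let $H$ be a Young subgroup. Then the fiber of $(P/H)_+ \to \So$ lies in
$\C_{\le -1}$, and $Z_H$ lies in $\C_{\le 0}$.
\end{lem}
\begin{proof}
For a variety $f \colon Y \to \Spec k$ put $M_c(Y) = f_!\So$. If $Y$ is
open in $\A^n$, then $Y_+ \simeq T^n \wedge M_c(Y)$. Since $p$ is
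inverted, $M_c$ is invariant under universal homeomorphisms \cite{EK}.

We prove the first assertion by induction on $N$. Let
$H = \Sigma_{N_1} \times \dots \times \Sigma_{N_t}$, and identify $\A^N$
with the space of tuples $(f_1,\dots,f_t)$ of monic polynomials of
degrees $N_i$. Let $Y_j \subseteq \A^N$ be the locally closed locus where
$f_1 \cdots f_t$ has exactly $j$ distinct roots. Then $Y_N = P/H$. By
localization the fiber of $(P/H)_+ \to \So$ is an iterated extension of
the spectra $\Sigma^{-1}T^N \wedge M_c(Y_j)$ for $j<N$.

Every root has a non-zero multiplicity vector $v \in \mathbb N^t$.
Consider a family of numbers $n_v \ge 0$ with $\sum n_v = j$ and
$\sum n_v v = (N_1,\dots,N_t)$. The map
$$(g_v)_v \mapsto
\Bigl(\prod_v g_v^{v_1}, \dots, \prod_v g_v^{v_t}\Bigr),$$
defined on tuples of monic polynomials of degrees $n_v$, is finite. The
preimage of $Y_j$ is $\Conf_j(\A^1)/\prod_v \Sigma_{n_v}$. The disjoint
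union of these preimages over all families $(n_v)$ maps to $Y_j$ by a
finite map which is bijective on geometric points, hence by a universal
homeomorphism. By induction $M_c(Y_j) \in \C_{\le 0}$ for $j<N$. This
proves the first assertion.

The stabilizers $H_\alpha$ in Lemma \ref{strata} are Young subgroups.
Since $P/H_\alpha$ is open in $\A^N$, we have $K_0(P/H_\alpha) = \Z$.
Every Thom spectrum over it is therefore of the form
$T^j \wedge (P/H_\alpha)_+$, and this lies in $\C_{\le 0}$.
\end{proof}

\begin{lem}\label{antisym}
For some $N \ge 1$ the endomorphism
$A_N = \sum_{g \in \Sigma_N} \sgn(g)\, g$ of $Z^{\wedge N}$ is zero.
\end{lem}
\begin{proof}
Let $Z$ have $r$ cells and let $n > r$. The homotopy of $\MGL$ vanishes
in negative Chow degree, so the $\MGL$-module $\MGL \wedge Z$ is free on
$r$ generators of Chow degree zero. The twist of $T \wedge T$ is
$\langle -1\rangle$, which is $1$ in $\MGL$. Thus $\Sigma_n$ permutes the
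tensor basis of $\MGL \wedge Z^{\wedge n}$ without signs. Every basis
element has two equal factors, so $\MGL \wedge A_n = 0$.

By Lemma \ref{universal} the adjoint
$\So \to Z^{\wedge n} \wedge (Z^{\wedge n})^\vee$ of $A_n$ factors
through a spectrum in $\C_1$. Its target lies in $\C_0$. Theorem
\ref{smashnil} gives $A_n^{\wedge m}=0$ for some $m$. Decomposing
$\Sigma_{nm}$ into cosets of $(\Sigma_n)^m$, we see that $A_{nm}$ factors
through $A_n^{\wedge m}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lowering}]
Choose $N$ as in Lemma \ref{antisym}, and apply Lemma \ref{skeleta} to
$K = \Delta^d/\partial\Delta^d$. All stabilizers of simplices of
$K^{\wedge N}$ are Young subgroups. The non-degenerate simplices of the
top dimension $dN$ are the shuffles, and $\Sigma_N$ permutes them freely.
Projecting to the top quotient and then collapsing $P$ gives a map
$$\pi \colon D_P(F) \to \bigvee_s \Sigma^{dN} Z^{\wedge N} \wedge P_+
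\to \bigvee_s \Sigma^{dN} Z^{\wedge N},$$
where $s$ runs over the orbits of shuffles. By Lemma \ref{young} the
fibers of both arrows lie in $\C_{\le dN-1}$. Hence so does the fiber of
$\pi$, and it suffices to show that $\pi \circ \mu = 0$.

Let $\varepsilon(s) = \pm 1$ be the coefficient of a shuffle $s$ in the
fundamental cycle of $K^{\wedge N}$. A permutation $g$ acts on this cycle
by $\sgn(g)^d$. As $d$ is odd, $\varepsilon(gs) = \sgn(g)\varepsilon(s)$.
By Lemma \ref{skeleta} the $s$-component of $\pi \circ \mu$ is the
collapse of $P$ followed by
$$\sum_{g \in \Sigma_N} \varepsilon(gs)\, \Sigma^{dN} g^{-1}
= \varepsilon(s)\, \Sigma^{dN} A_N = 0. \qedhere$$
\end{proof}

\section{Extended Powers at the Characteristic}\label{charp}
In this section $k = \F_p$ and we do not invert $p$. We fix a normed
spectrum $E$ over $B$ and a point $\Spec \kappa \to B$ with $\kappa$ of
characteristic $p$.

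\subsection{Symmetric Groups}
Let $G = \Sigma_N$ and $P_m = \Conf_N(\A^m)$. In this subsection $D(F)$
and $Z_H$ denote the colimits over $m$ of the spectra of Section
\ref{powers}. The colimit of the varieties $P_m/H$ is the geometric
classifying space of $H$. In characteristic $p$ this space is
$\A^1$-contractible when $H$ is a $p$-group \cite[Section 4.3]{MV}.

\begin{prop}\label{etaperiodic}
If $Z$ is paved with $r$ cells and $N > r$, then $\eta$ acts invertibly
on $D(\Sigma Z)_{(p)}$.
\end{prop}
\begin{proof}
We first show that the motive of $D(\Sigma Z)$ with coefficients in
$\Z_{(p)}$ is zero. By the transfer to a Sylow subgroup, the classifying
space of every $H \le G$ has motive $\Z_{(p)}$. By Lemma \ref{strata} and
the Thom isomorphism, the motive of $Z_H$ is an iterated extension of
motives $\Z_{(p)}(j)[2j]$, one for each $H$-orbit of tuples of cells.

We have $H^{2j+1,j}(k)=0$ for all $j$, and $H^{2j,j}(k)=0$ for $j \ne 0$.
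So these extensions split, and such motives may be regarded as graded
free $\Z_{(p)}$-modules. Let $L$ and $L_H$ be the modules corresponding
to $Z$ and $Z_H$. The map $L^{\otimes N} = L_e \to L_H$ is $H$-invariant,
and it is onto because it is onto on filtration quotients. The
coinvariants $(L^{\otimes N})_H$ are free of the same rank as $L_H$.
Hence $L_H = (L^{\otimes N})_H$.

It follows that for $K=\Delta^1/\partial \Delta^1$ the quotients and
connecting maps of the filtration in Lemma \ref{skeleta} form the
normalized complex of the simplicial module
$\mathrm{Sym}^N(L \otimes \widetilde\Z[K])$. By the d\'ecalage formula
\cite[I.4.3.2]{Illusie} its homology is $\Lambda^N L$, placed in degree
$N$. This is zero since $N > r$. The complex is therefore split exact,
and the motive of $D(\Sigma Z)$ vanishes.

Put $M = D(\Sigma Z)_{(p)}/\eta$. This spectrum is bounded below in the
homotopy $t$-structure, and $H\Z \wedge M = 0$. Suppose that $M \ne 0$,
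and let $\Pi$ be its lowest non-zero homotopy module. The corresponding
homotopy module of $H\Z \wedge M$ is $\Pi/\eta$, because
$K^M_* = K^{MW}_*/\eta$ \cite{Morel}. Thus $\Pi/\eta=0$. But $\eta$ acts
nilpotently on $M$, so $\Pi=0$, a contradiction.
\end{proof}

\subsection{Artin--Schreier Covers}
Now let $G = C_p$ act on $P = \A^1$ by translation. We embed $P$ in
$\Conf_p(\A^1)$ by $z \mapsto (z+i)_{i \in \F_p}$. Then $U = \A^1$, and
the cover $q \colon P \to U$ splits over $0 \in U$.

Twisting a finite pointed $C_p$-complex $K$ by $P$ gives a spectrum
$K_P \in \SH(U)$. Since both $P$ and $U$ are contractible, we have
$h_\sharp K_P \simeq \Sigma^\infty (K/C_p)$. The natural map
$0^*K_P \to h_\sharp K_P$ is the quotient map. The bundle
$q_*\mathcal O$ is trivial, so for $c \ge 0$ we get
$$D_P(S^c \wedge T^b) \simeq T^{bp} \wedge (S^{c\rho}/C_p),$$
where $\rho$ is the real regular representation. By Lemma \ref{factor}
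the $p$th power of every element of $\pi_{2b+c,b}E_\kappa$ factors
through $T^{bp}$ smashed with the quotient map
\begin{equation}\label{quotient}
S^{cp} \to S^{c\rho}/C_p.
\end{equation}
Below $\MU$ denotes the ordinary complex cobordism spectrum, regarded as
a constant motivic spectrum.

\begin{prop}\label{artin}
Let $x \in \pi_{2b+c,b}E_\kappa$.
\begin{enumerate}
\item If $p=2$ and $c=1$, then $x^2=0$.
\item If $c>0$ is even, then $x^p$ is divisible by $p$ in
$\pi_{*,*}(E_\kappa \wedge \MU)$.
\end{enumerate}
\end{prop}
\begin{proof}
Part (1) holds because $S^{\rho}/C_2$ is contractible.

For (2), let $\lambda$ be a non-trivial rotation representation of $C_p$
on the plane. For a suitable generator $g$, the spectrum
$\Sigma^{-1}(S(\lambda)_+)_P$ is the fiber of $1-g$ acting on
$q_\sharp \So \simeq q_*\So$. The unit $\So \to q_*\So$ is $g$-invariant,
so it gives a map $t \colon S^1 \to (S(\lambda)_+)_P$ in $\SH(U)$. Over
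$0$ this is a map of ordinary spectra which has degree $\pm 1$ on the
circle.

The composite of $t$ with the projection to $\So$ is determined by its
restriction to $0$, since $U=\A^1$. It therefore comes from the first
ordinary stable stem, and it vanishes in $\MU$. Using the cofiber
sequence $S^\lambda \to \Sigma S(\lambda)_+ \to S^1$, we can lift
$\Sigma t$ to a map
$$u_\lambda \colon S^2 \to (S^\lambda)_P \wedge \MU$$
whose restriction to $0$ is the unit, up to sign.

Write $c\rho = \mathbb R^c \oplus \lambda_1 \oplus \dots \oplus \lambda_j$
with $j \ge 1$. The product of $u_{\lambda_2}, \dots, u_{\lambda_j}$ gives
a map
$$(S^{cp-2} \wedge S^{\lambda_1})_P \to (S^{c\rho})_P \wedge \MU,$$
which again restricts to the unit up to sign. Apply the transformation
$0^* \to h_\sharp$ to it. We find that \eqref{quotient}, followed by the
unit of $\MU$, factors through a suspension of
$S^{\lambda_1} \to S^{\lambda_1}/C_p$. This is a map of degree $p$ between
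$2$-spheres.
\end{proof}

\section{Algebraic Cobordism}\label{cobordism}
We now put the preceding two sections together, beginning at a point of
the base.

\begin{thm}\label{pointwise}
Let $E$ be a normed spectrum over $B$, and let $\Spec \kappa \to B$ be a
point with $\kappa$ not formally real. If $a \ge 2b$ and
$x \in \pi_{a,b}E_\kappa$ has nilpotent image in
$\pi_{a,b}(\MGL \wedge E_\kappa)$, then $x$ is nilpotent.
\end{thm}
\begin{proof}
Replacing $x$ by a power, we may assume that its image is zero and that
$c = a-2b$ is even. We must show that $R = E_\kappa[x^{-1}]$ is zero. Let
$p$ be the exponential characteristic of $\kappa$. Since $-1$ is a sum of
squares in $\kappa$, there is a small subfield $k \sub[]{}\subseteq \kappa$.

By Lemma \ref{universal} the element $x$ factors through the base change
of a map $\iota \colon S^{a,b} \to F = \Sigma^{c+1}Z$ in $\SH(k)$, with
$Z$ paved. By Lemma \ref{factor} and Corollary \ref{awayfromp} a power of
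$x$ factors through a map which is smash nilpotent after inverting $p$.
Hence $R[1/p]=0$. This finishes the proof in characteristic zero. In
positive characteristic it shows that $p$ is nilpotent in $\pi_{0,0}R$.

Suppose that $c=0$, and choose $N$ as in Proposition \ref{etaperiodic}.
For large $m$ the variety $P_m$ has a rational point $\sigma$. The class
$\mu \circ (\iota^{\wedge N} \wedge \sigma)$ is divisible by $\eta$ in
$D(F)_{(p)}$. By compactness some multiple of it by an integer $n$ prime
to $p$ is divisible by $\eta$ in $D_{P_m}(F)$, after enlarging $m$. The
map $D_{P_m}(F)_\kappa \to E_\kappa$ of Lemma \ref{factor} now gives
$$n x^N = \eta z,$$
with $z \in \pi_{*,*}E_\kappa$ of Chow degree $1$. If $p$ is odd, then
$4\eta = 0$ over $\F_p$. If $p=2$, then $z^2=0$ by Proposition
\ref{artin}. In both cases an integer prime to $p$ is nilpotent in
$\pi_{0,0}R$. Thus $R=0$.

Suppose that $c>0$. Let $R_0$ be the ordinary ring spectrum of maps from
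$\So$ to $R$. By Proposition \ref{artin} the number $p$ is invertible in
$\pi_0(R_0 \wedge \MU)$. It is also nilpotent there, so
$R_0 \wedge \MU=0$. The nilpotence theorem \cite{DHS} gives $R_0=0$, and
hence $R=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The map $E \to \MGL \wedge E$ is multiplicative, which gives one
implication. The other follows from Theorem \ref{pointwise} and Lemma
\ref{points}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vanishing}]
We may assume that the base is affine. By Lemma \ref{points}, applied to
the unit, it suffices to show that $E_\kappa=0$ for every residue field
$\kappa$. If $\kappa$ is not formally real, this is Theorem
\ref{pointwise}. Otherwise let $\kappa' = \kappa(\sqrt{-1})$. The same
theorem gives $E_{\kappa'}=0$. The cover
$q \colon \Spec \kappa' \to \Spec \kappa$ is pulled back from
$\Conf_2(\A^1)/\Sigma_2$ along the polynomial $z^2+1$. We therefore have
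a norm map $q_\otimes E_{\kappa'} \to E_\kappa$. It preserves the unit and
its source is zero, so $E_\kappa=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{may}]
By \cite{BHahn} we have $\MGL[1/p] \wedge E=0$. In characteristic zero we
apply Theorem \ref{vanishing}. In positive characteristic the element
$p \in \pi_{0,0}E$ is nilpotent in $\MGL \wedge E$, and we apply Theorem
\ref{main}.
\end{proof}

\section{Cell Spectra}\label{cells}
Let $k$ be a small field of exponential characteristic $p$. We work in
$\SH(k)[1/p]$, and $\ell$ denotes a prime different from $p$. No norms
occur in this section.

\begin{thm}\label{smashnil}
Let $n \ge 1$, let $W \in \C_n$, and let $M \in \C_{\le n-1}$. Then every
composite $\So \xrightarrow{u} W \xrightarrow{g} M$ is smash nilpotent.
\end{thm}

We use the following known results.
\begin{enumerate}
\item[(a)] The $j$th slice of $\MGL$ is a finite sum of copies of
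$T^j \wedge H\Z$, and the $j$th stage of its slice tower is
$j$-connective \cite{Hoyois}. In particular the homotopy of $\MGL$
vanishes in negative Chow degree.
\item[(b)] The map
$H^{i,j}(k;\Z/\ell) \to H^i_{\text{\'et}}(k;\mu_\ell^{\otimes j})$ induced
by \'etale localization is an isomorphism for $i \le j$, and its source is
zero for $i>j$ \cite{Voe2}.
\item[(c)] For a finite cell spectrum $C$ the totalization of
$\MGL^{\wedge \bullet+1} \wedge C$ is the $\eta$-completion of $C$
\cite{Mantovani}. If $C$ is killed by a power of $\ell$, then
$\eta$-completion does not change $\pi_{*,*}C$. For odd $\ell$ this holds
because $\eta$ is $2$-power torsion over $k$. For $\ell=2$ see \cite{HKO}
and \cite[Section 5]{BHop}.
\item[(d)] There is a finite cell spectrum $V$, generating the same thick
tensor ideal as $\So/\ell$, and a map $\tau \colon \Sigma^{0,-r}V \to V$
with $r>0$, such that $Y \wedge V \to Y \wedge V[\tau^{-1}]$ is \'etale
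localization for every $Y$ \cite{BEO}. Here $V$ is a quotient of $\So$ by
powers of $\ell$ and of the class $[-1]$, which is nilpotent over $k$.
\item[(e)] The category of $\ell$-complete \'etale motivic spectra is
equivalent to that of $\ell$-complete \'etale hypersheaves of spectra on
$\Spec k$ \cite{Bachmann}. Taking the stalk gives a colimit-preserving
symmetric monoidal functor $\mathrm{Re}$ from $\SH(k)[1/p]$ to
$\ell$-complete spectra, with $\mathrm{Re}(T) \simeq S^2$. If
$\mathrm{Re}(Y)=0$, then the \'etale localization of $Y \wedge V$ is zero.
\item[(f)] Since $k$ is not formally real, the rational sphere is
$H\mathbb Q$ \cite[Chapter 16]{CD}.
\end{enumerate}

Let us say that $Y$ is {\em bounded by $c$} if $\pi_{a,b}Y=0$ for
$a-2b>c$. Fix $\ell$, and let $\Gamma$ be the fiber of
$V \to V[\tau^{-1}]$.

\begin{lem}\label{bounded}
The spectrum $\Gamma$ is bounded by some integer.
\end{lem}
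\begin{proof}
By (b) the motivic and \'etale cohomology of $k$ differ only when
$j<i\le \mathrm{cd}_\ell(k)$. There the Chow degree $2j-i$ is less than
$\mathrm{cd}_\ell(k)$. By (d) it follows that $H\Z \wedge \Gamma$ is
bounded.

Let $C$ be the cofiber of $\tau$. It is also the cofiber of the induced
self-map of $\Gamma$, so $H\Z \wedge C$ is bounded by some $c$. By (a) the
slice filtration of $\MGL$ induces a finite filtration on each group
$\pi_{a,b}(\MGL \wedge C)$, and so $\MGL \wedge C$ is bounded by $c$. Each
$\MGL^{\wedge s+1} \wedge C$ is a sum of spectra
$T^j \wedge \MGL \wedge C$, so it is bounded by $c$ as well. By (c) the
same holds for $C$. Finally, $\Sigma\Gamma$ is a sequential colimit of
iterated extensions of the spectra $\Sigma^{0,rj}C$ with $j \ge 1$. All of
these are bounded by $c$.
\end{proof}

For a map $y \colon \So \to Y$ we write $\Tel(y)$ for the colimit of
$\So \to Y \to Y^{\wedge 2} \to \cdots$. It is zero if and only if $y$ is
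smash nilpotent.

\begin{lem}\label{etale}
For some $m$ the map
$u^{\wedge m} \wedge V \colon V \to W^{\wedge m} \wedge V$ lifts to
$W^{\wedge m} \wedge \Gamma$.
\end{lem}
\begin{proof}
Since $n \ge 1$, the map $u$ vanishes in $\MGL \wedge W$ by (a). By Lemma
\ref{universal} it factors through a map $\iota \colon \So \to \Sigma Z$
with $Z \in \C_0$. The spectrum $\mathrm{Re}(\Sigma Z)$ has only
odd-dimensional cells. The even homotopy groups of finite spectra of this
kind are finite. Hence $\mathrm{Re}(\iota)$ is the $\ell$-completion of a
map from the ordinary sphere to a finite spectrum with odd-dimensional
cells. Such a map is zero in $\MU$-homology, so it is smash nilpotent by
\cite{DHS}.

By (d) and (e) we get $\Tel(\iota) \wedge V[\tau^{-1}]=0$. Since $V$ is
compact, the composite $V \to W^{\wedge m} \wedge V[\tau^{-1}]$ is zero
for large $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{smashnil}]
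Put $y = g \circ u$. By (f) the map $u$ is rationally zero, so $\Tel(y)$
is rationally zero. It remains to show that $\Tel(y) \wedge V=0$ for each
prime $\ell \ne p$.

Let $\gamma \colon V \to W^{\wedge m} \wedge \Gamma$ be the lift given by
Lemma \ref{etale}. Suppose that $\Gamma$ is bounded by $c$ and that the
cells of $V$ have Chow degree at least $-v$. Consider
$$g^{\wedge j} \wedge \gamma \colon W^{\wedge j} \wedge V \to
M^{\wedge j} \wedge W^{\wedge m} \wedge \Gamma.$$
The cells of the source have Chow degree at least $nj-v$. The target is
bounded by $(n-1)j+nm+c$. Thus the map is zero for $j > nm+c+v$. Since
$y^{\wedge (j+m)} \wedge V$ factors through it, we conclude that
$\Tel(y) \wedge V=0$.
\end{proof}

\end{document}
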